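\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}

\title[Rationality problem for central quotients of norm one groups]
{Rationality problem for central quotients of norm one groups of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
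Let $D$ be a central division algebra of degree $p=2$ or $3$.
We classify, up to stable birational equivalence, the reductive groups whose adjoint group is a product of Weil restrictions of $\PGL_1(D)$ and on whose root datum the Galois action has order prime to $p$.
Besides the flabby class, the answer involves a new invariant: a Galois representation over $\bF_p$, taken modulo permutation representations.
Consequently, over every number field and every $\ell$-adic field, there is a semisimple group which is a direct factor of a rational variety and has a stably permutation Picard lattice, but is not stably rational.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{seInt}

Let $k$ be a field and $H$ be a connected reductive $k$-group.
The variety $H$ becomes rational over a separable closure $\overline{k}$ of $k$, and the rationality problem for $H$ asks whether it is rational, or at least stably rational, over $k$.
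Chevalley \cite{Che54} showed that the answer can be negative for tori.
Stable rationality of tori was later settled through the work of Swan \cite{Swa69}, Endo and Miyata \cite{EM73}, \cite{EM75}, Lenstra \cite{Len74}, Voskresenskii \cite{Vos74} and Colliot-Th\'el\`ene and Sansuc \cite{CTS77}.
If $X$ is a smooth compactification of a torus $T$, then $T$ is stably $k$-rational exactly when the Galois lattice $\Pic\overline{X}$ is stably permutation.
By Saltman \cite{Sal84}, $T$ is retract $k$-rational exactly when this lattice is invertible.
The two properties differ already in dimension $4$ (see Hoshi and Yamasaki \cite{HY17}).
The same lattice underlies the stably rational surfaces of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCTSSD85}; see also Tschinkel and Zhang \cite{TZ26}.

The criterion for tori extends to quasi-split groups by the Bruhat decomposition.
For a general $H$, the Picard lattice is still an obstruction to stable rationality, and its class was determined by Borovoi and Kunyavskii \cite{BK04} and Colliot-Th\'el\`ene \cite{CT08}.
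A second obstruction comes from $R$-equivalence.
It accounts for the non-rational simply connected groups of Platonov \cite{Pla76} and the non-rational adjoint groups of Merkurjev \cite{Mer96}; we refer to Chernousov and Platonov \cite{CP98} and Gille \cite{Gil09} for further examples.
These groups are not even retract rational.
It remains to decide whether there is any further obstruction.

\begin{problem}
Let $H$ be a retract $k$-rational connected reductive group which has a smooth compactification $X$ with $\Pic\overline{X}$ stably permutation.
Is $H$ stably $k$-rational?
\end{problem}

Retract rational complex varieties which are not stably rational were constructed recently in \cite{RR26}.
For linear algebraic groups, and likewise for direct factors of rational varieties, the Picard lattice has been, as far as we know, the only means of separating stable rationality from retract rationality.
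In this paper we construct another invariant, show that it completes the stable birational classification for a natural class of groups, and deduce a negative answer to the Problem.

Let $D$ be a central division $k$-algebra of prime degree $p\neq{\rm char}\,k$.
Let $L/k$ be a finite Galois extension whose group $G$ has order prime to $p$.
We keep this notation throughout.
We say that a connected reductive $k$-group $H$ is {\it of type $(D,L)$} if the torus $H/[H,H]$ is split by $L$ and the adjoint group $H^{\rm ad}$ is isomorphic to $R_{K/k}(\PGL_1(D))$ for some \'etale $k$-algebra $K$ split by $L$.
Here $R_{K/k}$ denotes base change to $K$ followed by Weil restriction.
We allow $K=0$, so all tori split by $L$ are included.
Fix such an isomorphism and put
\[
H^\sharp=H\times_{H^{\rm ad}}R_{K/k}(\GL_1(D)).
\]
Let $M_H$ and $P_K$ be the character lattices of $H^\sharp/[H^\sharp,H^\sharp]$ and $R_{K/k}(\bG_m)$ respectively.
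The reduced norm gives a map of $G$-lattices $P_K\to M_H$, and we set
\[
W_H={\rm Image}(P_K\to M_H/pM_H).
\]
We write $[M]^{fl}$ for the flabby class of a $G$-lattice $M$ (see Section \ref{sePre}).
For a finite $\bF_p[G]$-module $W$, we write $[W]$ for its class in the Grothendieck group of $\bF_p[G]$-modules modulo the subgroup generated by permutation modules.
Since $\bF_p[G]$ is semisimple, $[W]=[W']$ means that $W\oplus\Pi\simeq W'\oplus\Pi'$ for some permutation $\bF_p[G]$-modules $\Pi$ and $\Pi'$.

Our main result is the following classification.

\begin{theorem}\label{th1}
Let $H$ and $H'$ be connected reductive $k$-groups of type $(D,L)$.\\
{\rm (i)} If $H$ and $H'$ are stably birationally $k$-equivalent, then
\[
[M_H]^{fl}=[M_{H'}]^{fl}\quad\text{and}\quad [W_H]=[W_{H'}].
\]
{\rm (ii)} Assume that $\SL_1(D)$ is stably $k$-rational, as is always the case for $p=2,3$.
Then the converse of {\rm (i)} holds.
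In particular, $H$ is stably $k$-rational if and only if $[M_H]^{fl}=0$ and $[W_H]=0$.\\
{\rm (iii)} Under the same assumption, the following are equivalent: $H$ is retract $k$-rational; $H$ is a direct factor of a $k$-rational variety; $[M_H]^{fl}$ is invertible.
\end{theorem}

The class $[M_H]^{fl}$ is that of the Picard lattice (Corollary \ref{corPic}).
The new invariant is $[W_H]$, and for semisimple groups it is complete by itself.

\begin{theorem}\label{th2}
Assume that $\SL_1(D)$ is stably $k$-rational, e.g. $p=2,3$.
Let $K$, $K'$ be \'etale $k$-algebras split by $L$, and let $\mu\leq R_{K/k}(\mu_p)$, $\mu'\leq R_{K'/k}(\mu_p)$ be $k$-subgroups with character modules $\widehat{\mu}$, $\widehat{\mu}'$.
Put
\[
H=R_{K/k}(\SL_1(D))/\mu,\qquad H'=R_{K'/k}(\SL_1(D))/\mu'.
\]
{\rm (i)} $H$ is a direct factor of a $k$-rational variety, and hence is retract $k$-rational.\\
{\rm (ii)} $H$ and $H'$ are stably birationally $k$-equivalent if and only if $[\widehat{\mu}]=[\widehat{\mu}']$.
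In particular, $H$ is stably $k$-rational if and only if $[\widehat{\mu}]=0$.
\end{theorem}

The following case answers the Problem.
Every number field and every $\ell$-adic field has $D$ and $L$ as required.

\begin{theorem}\label{th3}
Let $D$ be a quaternion division algebra and $G=\langle\sigma\rangle$ be cyclic of order $7$.
Let $\mu\leq R_{L/k}(\mu_2)$ be the subgroup with character module $\bF_2[G]/(1+\sigma+\sigma^3)$.
Then the semisimple group $H=R_{L/k}(\SL_1(D))/\mu$ of dimension $21$ has the following properties.\\
{\rm (i)} $H$ is a direct factor of a $k$-rational variety.
It is rational over $L$ and over every field which splits $D$.\\
{\rm (ii)} $\Pic\overline{X}$ is stably permutation for every smooth compactification $X$ of $H$.\\
{\rm (iii)} $H$ is not stably $k$-rational.
Moreover, no two of the groups $H^n$ $(n\geq 1)$ are stably birationally $k$-equivalent, and none of them is stably birationally $k$-equivalent to a torus.
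\end{theorem}

For suitable $D$ and $L$ over $\bQ$, this group is also rational over every completion of $\bQ$ (Corollary \ref{corLoc}).

The invariant is modelled on Swan's argument \cite{Swa69}, which compares the unit groups of a variety and of its open subsets.
We use rational functions modulo reduced norms of $D$ instead of units.
Such a class has a residue only along divisors whose function field does not split $D$.
Residues of this kind are part of Rost's theory of cycle complexes \cite{Ros96}, and the idea of disregarding anisotropic subvarieties appears in Vishik's isotropic Chow groups \cite{Vis22}.
We prove directly the few properties that are needed, and we use no resolution of singularities.

Section \ref{sePre} recalls the facts on tori and reduced norms on which the proofs depend.
Theorem \ref{th1} is proved in Section \ref{seProof1}, and Theorems \ref{th2} and \ref{th3} are derived from it in Section \ref{seProof2}.
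The appendix applies Theorem \ref{th1} to isotropic groups over $\ell$-adic fields.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sePre}

Let $X$ and $X'$ be geometrically integral $k$-varieties.
They are {\it stably birationally $k$-equivalent}, written $X\sim X'$, if $X\times\bA^r$ and $X'\times\bA^s$ are $k$-birational for some $r,s$.
We call $X$ {\it stably $k$-rational} if $X\sim{\rm Spec}\,k$, and a {\it direct factor of a $k$-rational variety} if $X\times Y$ is $k$-rational for some $Y$.
We call $X$ {\it retract $k$-rational} if there are dense open subsets $V\subset X$, $U\subset\bA^b$ and morphisms $V\to U\to V$ whose composite is the identity.
Each of these three properties is invariant under $\sim$ and implies the next one (see \cite[Section 1]{CTS07}).
Note that $k$ is infinite, because it carries $D$.

A {\it $G$-lattice} is a $\bZ[G]$-module which is free of finite rank over $\bZ$.
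It is {\it permutation} if $G$ permutes one of its bases, and {\it invertible} if it is a direct summand of a permutation lattice.
The permutation lattices are the lattices $P_K$ with $K$ \'etale and split by $L$.
Two lattices are {\it similar} if they become isomorphic after adding permutation lattices, and a lattice similar to $0$ is {\it stably permutation}.
Every $G$-lattice $M$ fits into an exact sequence $0\to M\to P\to I\to 0$ with $P$ permutation and $\widehat{H}^{-1}(G',I)=0$ for all $G'\leq G$.
The similarity class of $I$ depends only on $M$; it is the {\it flabby class} $[M]^{fl}$.
It is additive in $M$, and $[M]^{fl}=[N]^{fl}$ whenever $M\subset N$ with $N/M$ permutation (see \cite{EM75}, \cite[Section 1]{CTS77}).

Let $T_M$ denote the $k$-torus split by $L$ with character lattice $M$.
The next theorem holds for every finite Galois extension.

\begin{theorem}[{Endo and Miyata \cite[Theorem 1.6]{EM73}, Voskresenskii \cite[Theorem 2]{Vos74}, Saltman \cite[Theorem 3.14]{Sal84}}]\label{thTori}
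Let $M$ and $M'$ be $G$-lattices.\\
{\rm (i)} $T_M\sim T_{M'}$ if and only if $[M]^{fl}=[M']^{fl}$.\\
{\rm (ii)} $T_M$ is retract $k$-rational if and only if $[M]^{fl}$ is invertible.
\end{theorem}

For smooth projective varieties $X$ which are rational over $\overline{k}$, the similarity class of $\Pic\overline{X}$ is invariant under $\sim$.
For a smooth compactification of $T_M$ it equals $[M]^{fl}$ (see \cite[Section 4]{Vos98}).

For a field $F\supset k$, put $D_F=D\otimes_kF$.
Its index $\ind D_F$ is $p$ or $1$, according as it is a division algebra or split.
Let $\GL_1(D)$ be the $k$-group of units of $D$, let $\SL_1(D)$ be the kernel of the reduced norm $\Nrd:\GL_1(D)\to\bG_m$, and let $\PGL_1(D)=\GL_1(D)/\bG_m$.

\begin{theorem}[{Wang \cite{Wan50}, Gille \cite[Th\'eor\`eme 5.9]{Gil09}}]\label{thSL}
The variety $\SL_1(D)$ is retract $k$-rational.
\end{theorem}

Indeed, $SK_1(D_F)=1$ for all $F$ by Wang's theorem, so Gille's criterion applies to $\SL_2(D)\sim\SL_1(D)$.
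For $p=2,3$ the group $\SL_1(D)$ is even $k$-rational.
It has rank at most $2$, its variety of maximal tori is $k$-rational (\cite{Che54}, \cite[Expos\'e XIV, Th\'eor\`eme 6.1]{SGA3}), and tori of dimension at most $2$ are rational (\cite[Section 4.9]{Vos98}).

\begin{theorem}[{Bloch and Ogus \cite{BO74}, see \cite[Sections 3.8, 4.1]{CT95}}]\label{thPur}
Let $X$ be a smooth integral variety over a field $F$ of characteristic different from $p$.
If a class in $H^3(F(X),\mu_p^{\otimes 2})$ has zero residue at all points of codimension one of $X$, then it has zero residue at every discrete valuation of $F(X)/F$ with a center on $X$.
\end{theorem}

For a field $F\supset k$, we set
\[
C(F)=F^\times/\Nrd(D_F^\times).
\]
This is an $\bF_p$-vector space.
The following two lemmas are standard.

\begin{lemma}\label{lemNorm}
Let $F'/F$ be a finite extension of fields containing $k$.
Then $N_{F'/F}(\Nrd(D_{F'}^\times))\subset\Nrd(D_F^\times)$.
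If $p\nmid[F':F]$, then $C(F)\to C(F')$ is injective.
\end{lemma}
\begin{proof}
Put $m=[F':F]$.
The regular representation of $F'$ embeds $D_{F'}$ in $M_m(D_F)$, and the reduced norm of $M_m(D_F)$ restricts to $N_{F'/F}\circ\Nrd$.
By Gaussian elimination, $\GL_m(D_F)$ and $D_F^\times$ have the same reduced norms.
This proves the first assertion.
It follows that the kernel of $C(F)\to C(F')$ is killed by $m$, which gives the second.
\end{proof}

\begin{lemma}\label{lemSp}
Let $R\supset k$ be a regular local ring with fraction field $F$ and residue field $\kappa$.\\
{\rm (i)} If $D_\kappa$ is a division algebra, then so is $D_F$.\\
{\rm (ii)} If $u\in R^\times$ lies in $\Nrd(D_F^\times)$, then its image in $\kappa$ lies in $\Nrd(D_\kappa^\times)$.\\
{\rm (iii)} If $R$ is the ring of a discrete valuation $v$, then $\ind D_\kappa$ divides $v(\Nrd x)$ for all $x\in D_F^\times$.
\end{lemma}
\begin{proof}
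Dividing by one regular parameter at a time, we reduce (i) and (ii) to the case of a discrete valuation ring with uniformizer $\pi$.
There is nothing to prove if $D_\kappa$ is split.
Otherwise write $0\neq x\in D_F$ as $\pi^mx_0$, where $x_0\in D\otimes_kR$ has non-zero image $\overline{x}_0\in D_\kappa$.
Then $\Nrd x=\pi^{mp}\Nrd x_0$, and $\Nrd x_0$ is a unit which reduces to $\Nrd\overline{x}_0$.
All three assertions follow.
\end{proof}

In particular, if a smooth integral $F$-variety $Y$ has an $F$-point, then $C(F)\to C(F(Y))$ is injective and $\ind D_{F(Y)}=\ind D_F$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th1}}\label{seProof1}

We first put the groups in a normal form.
A map of $G$-lattices $\varphi:P_K\to M$ defines a homomorphism $\varphi^*:T_M\to R_{K/k}(\bG_m)$.
We set
\begin{align*}
H(M,\varphi)&=\{(t,x)\in T_M\times R_{K/k}(\GL_1(D))\mid \varphi^*(t)=\Nrd x\},\\
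W(\varphi)&=(\varphi(P_K)+pM)/pM.
\end{align*}
The group $H(M,\varphi)$ is an extension of $T_M$ by $R_{K/k}(\SL_1(D))$, so it is smooth and connected.

\begin{lemma}\label{lemForm}
Let $H$ be of type $(D,L)$ and $\varphi:P_K\to M_H$ be the map given by the reduced norm.
Then $H\sim H^\sharp\simeq H(M_H,\varphi)$.
\end{lemma}
\begin{proof}
The group $H^\sharp$ is a central extension of $H$ by $R_{K/k}(\bG_m)$.
Hence it is connected reductive, and $H^\sharp\sim H$ by Hilbert's Theorem 90.
The torus $T=H^\sharp/[H^\sharp,H^\sharp]$ is an extension of $H/[H,H]$ by a quotient of $R_{K/k}(\bG_m)$, so it is split by $L$.
The projection $H^\sharp\to R_{K/k}(\GL_1(D))$ is surjective with central kernel.
It induces a central isogeny from $[H^\sharp,H^\sharp]$ onto the simply connected group $R_{K/k}(\SL_1(D))$, which must be an isomorphism.
Thus $H^\sharp\to H(M_H,\varphi)$ is a morphism of extensions of $T$ by $R_{K/k}(\SL_1(D))$, and hence an isomorphism.
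\end{proof}

Next we define the invariant.
Let $v$ be a discrete valuation, trivial on $k$, of a field $F\supset k$, with residue field $\kappa(v)$.
By Lemma \ref{lemSp} (iii), it induces a residue map
\[
\partial_v:C(F)\to\bZ/(\ind D_{\kappa(v)})\bZ,\qquad f\mapsto v(f).
\]
For a smooth integral variety $Y$ over a field $F\supset k$, we put
\[
A(Y)=\{f\in C(F(Y))\mid \partial_yf=0\text{ for all }y\in Y\text{ of codimension one}\}.
\]
For a smooth geometrically integral $k$-variety $X$, we put
\[
E(X)={\rm Coker}\bigl(C(L)\to A(X_L)\bigr).
\]
Since $D$ is defined over $k$, the group $G$ acts on $C(L(X))$ compatibly with residues.
Hence $E(X)$ is an $\bF_p[G]$-module.

\begin{proposition}\label{propInv}
Let $X$ and $X'$ be $k$-birational smooth geometrically integral $k$-varieties with $\Pic X_L=\Pic X'_L=0$.
Then $E(X)\oplus\Pi\simeq E(X')\oplus\Pi'$ for some finite permutation $\bF_p[G]$-modules $\Pi$ and $\Pi'$.
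\end{proposition}
\begin{proof}
Let $U$ be a common dense open $k$-subvariety.
Let $\Sigma$ be the finite $G$-set of points $x\in X_L\setminus U_L$ of codimension one in $X_L$ such that $D_{L(x)}$ is a division algebra.
The residues give an exact sequence of $\bF_p[G]$-modules
\[
0\to E(X)\to E(U)\to\bF_p[\Sigma].
\]
The last map is onto, because every prime divisor of $X_L$ is principal.
By Maschke's theorem, $E(U)\simeq E(X)\oplus\bF_p[\Sigma]$.
The same argument applies to $X'$.
\end{proof}

We need three lemmas to compute $E(H(M,\varphi))$.
In them, $F$ is any field containing $k$.

\begin{lemma}\label{lemFib}
Let $\pi:Y\to Z$ be a smooth morphism of smooth integral $F$-varieties such that every fiber $Y_z$ is integral and has an $F(z)$-point.
Assume that $A(Y_\eta)=C(F(Z))$ for the generic fiber $Y_\eta$.
Then $\pi^*:A(Z)\to A(Y)$ is an isomorphism.
\end{lemma}
\begin{proof}
By Lemma \ref{lemSp}, $\pi^*:C(F(Z))\to C(F(Y))$ is injective.
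Its image contains $A(Y)$, since $A(Y)\subset A(Y_\eta)$.
Let $f\in C(F(Z))$.
A point of codimension one of $Y$ either lies on $Y_\eta$, in which case $\pi^*f$ has zero residue there, or is the generic point $y$ of $Y_z$ for some $z\in Z$ of codimension one.
In the second case the ramification index is $1$, and $\ind D_{F(y)}=\ind D_{F(z)}$ by Lemma \ref{lemSp}.
Hence $\partial_y(\pi^*f)=\partial_zf$.
Since every such $z$ occurs, $\pi^*f\in A(Y)$ if and only if $f\in A(Z)$.
\end{proof}

\begin{lemma}\label{lemAff}
We have $A(\bA^b_F)=C(F)$ for all $b\geq 0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemFib} and induction, it suffices to treat $b=1$.
Let $q\in F[t]$ be monic and irreducible with a root $\theta$, and put $e=\ind D_{F(\theta)}$.
We claim that $q^e$ is a reduced norm from $D_{F(t)}$.
This is clear if $e=p$.
If $e=1$, then $t-\theta$ is a reduced norm from the split algebra $D_{F(\theta)(t)}$, and its norm $q$ is a reduced norm by Lemma \ref{lemNorm}.
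A rational function with zero residues on $\bA^1_F$ is a constant times a product of powers of such elements $q^e$.
\end{proof}

\begin{lemma}\label{lemSL}
We have $A(\SL_1(D)_F)=C(F)$.
\end{lemma}
\begin{proof}
Put $S=\SL_1(D)_F$ and let $f\in F(S)^\times$ represent an element of $A(S)$.
We first show that $\partial_vf=0$ for every discrete valuation $v$ of $F(S)/F$.

The residue at $v$ of $[D]\cup(f)\in H^3(F(S),\mu_p^{\otimes 2})$ is $\pm v(f)[D_{\kappa(v)}]$, which vanishes exactly when $\partial_vf=0$.
So Theorem \ref{thPur} gives the claim when $v$ has a center on $S$.
If $v$ has no center on $S$, then the generic element $g\in S(F(S))\subset D_{F(S)}$ is not integral at $v$.
Write $g=\pi^{-m}g_0$, where $\pi$ is a uniformizer, $m>0$, and $g_0$ is integral with non-zero reduction.
Then $\Nrd g_0=\pi^{mp}$, so the reduction of $g_0$ is a zero divisor.
Hence $D_{\kappa(v)}$ is split, and the target of $\partial_v$ is zero.

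By Theorem \ref{thSL}, there are dense open subsets $V\subset S$, $U\subset\bA^b_F$ and morphisms $i:V\to U$, $r:U\to V$ with $r\circ i={\rm id}$.
Shrinking $V$ and $U$, we may assume that $f$ is a unit on $V$.
A discrete valuation $w$ of $F(U)/F$ is either trivial on $F(S)$, or restricts to a multiple of a discrete valuation $v$ with $\kappa(v)\subset\kappa(w)$.
In both cases $\partial_w(r^*f)=0$.
By Lemma \ref{lemAff}, there is $c\in F^\times$ such that $r^*f/c$ is a reduced norm from $D_{F(U)}$.
Apply Lemma \ref{lemSp} (ii) to the local ring of $U$ at the generic point of $i(V)$.
It shows that $f/c$ is a reduced norm from $D_{F(S)}$.
\end{proof}

\begin{proposition}\label{propE}
Let $H=H(M,\varphi)$.
Then $\Pic H_L=0$, and there is an exact sequence of $\bF_p[G]$-modules
\[
0\to W(\varphi)\to M/pM\to E(H)\to 0.
\]
\end{proposition}
\begin{proof}
Let $e_1,\ldots,e_n$ be the permutation basis of $P_K$, and put $\psi_i=\varphi(e_i)$ and $T=(T_M)_L$.
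Then
\[
H_L=\{(t,x_1,\ldots,x_n)\in T\times\GL_1(D)_L^n\mid \psi_i(t)=\Nrd x_i\ (1\leq i\leq n)\}.
\]
Over $\overline{k}$ this variety is isomorphic to $T\times\SL_p^n$, which has trivial Picard group and unit group $\overline{k}^\times\times M$.
Since $\Gal(\overline{k}/L)$ acts trivially on $M$, we get $\Pic H_L=H^1(L,\overline{k}^\times\times M)=0$.

Characters are units on $H_L$, so they define a $G$-map $M/pM\to E(H)$.
We must show that it is onto with kernel $W(\varphi)$, and for this we may ignore the action of $G$.
By the theory of elementary divisors, $M$ has a $\bZ$-basis $\chi_1,\ldots,\chi_d$ such that
\begin{equation}\label{eqSpan}
\bZ\psi_1+\cdots+\bZ\psi_n+pM=\bZ\chi_1+\cdots+\bZ\chi_a+pM,
\end{equation}
where $a=\dim_{\bF_p}W(\varphi)$.
Consider the smooth connected $L$-groups
\begin{align*}
Z&=\{(t,y_1,\ldots,y_a)\in T\times\GL_1(D)_L^a\mid\chi_j(t)=\Nrd y_j\ (1\leq j\leq a)\},\\
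Y&=H_L\times_TZ.
\end{align*}
We factor $Y\to H_L$ by forgetting the coordinates $y_j$ one at a time, and $Y\to Z$ by forgetting the coordinates $x_i$ one at a time.
Each step is a base change of the smooth morphism $\Nrd:\GL_1(D)\to\bG_m$.
Take a point of the target of such a step, with residue field $F$.
By \eqref{eqSpan}, the prescribed reduced norm of the forgotten coordinate is a monomial in the reduced norms of the remaining coordinates, multiplied by a $p$-th power in $F^\times$.
It therefore lies in $\Nrd(D_F^\times)$, and the fiber is isomorphic to $\SL_1(D)_F$.
Lemmas \ref{lemFib} and \ref{lemSL} now give isomorphisms
\[
A(H_L)\simeq A(Y)\simeq A(Z),
\]
compatible with the maps from $C(L)$ and from $M$.

The variety $Z\simeq\GL_1(D)_L^a\times\bG_m^{d-a}$ is the complement, in an affine space over $L$, of the divisors $\Nrd y_j=0$ $(j\leq a)$ and $\chi_j=0$ $(j>a)$.
The function field of a divisor of the first kind splits $D$, because $y_j$ is a non-zero zero divisor there.
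A divisor of the second kind is $L$-rational.
It does not split $D$, because $D_L$ is a division algebra.
By Lemma \ref{lemAff}, we obtain an exact sequence
\[
0\to C(L)\to A(Z)\to\bF_p^{\,d-a},
\]
in which $\chi_{a+1},\ldots,\chi_d$ map to the standard basis.
The characters $\chi_1,\ldots,\chi_a$ are reduced norms on $Z$, so they vanish in $A(Z)$.
Thus $M/pM\to A(Z)/C(L)$ is onto, and its kernel is spanned by $\chi_1,\ldots,\chi_a$.
By \eqref{eqSpan}, this kernel is $W(\varphi)$.
\end{proof}

{\it Proof of Theorem \ref{th1}} (i).
By Lemma \ref{lemForm}, we may assume that $H=H(M,\varphi)$ and $H'=H(M',\varphi')$ with $M=M_H$ and $M'=M_{H'}$.
For some $r$ and $s$, the groups
\[
H\times\bG_m^r=H(M\oplus\bZ^r,\varphi)\quad\text{and}\quad H'\times\bG_m^s=H(M'\oplus\bZ^s,\varphi')
\]
are $k$-birational.
Propositions \ref{propInv} and \ref{propE} give
\begin{equation}\label{eqE}
[M/pM]-[W(\varphi)]=[M'/pM']-[W(\varphi')].
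\end{equation}

Let $F$ be the function field of the Severi--Brauer variety of $D$.
Then $F$ splits $D$ and $\Gal(LF/F)=G$.
The determinant $\GL_p\to\bG_m$ has a section, so
\begin{equation}\label{eqSplit}
H_F\simeq\bigl(T_M\times R_{K/k}(\SL_p)\bigr)_F\sim(T_M)_F
\end{equation}
as $F$-varieties, and similarly for $H'$.
Theorem \ref{thTori} over $F$ gives $[M]^{fl}=[M']^{fl}$.
The same theorem over $k$ then gives $T_M\sim T_{M'}$.
Applying \eqref{eqE} to these two tori, we find $[M/pM]=[M'/pM']$.
Hence $[W(\varphi)]=[W(\varphi')]$.\qed\\

For the converse we prepare two more lemmas.
In the rest of the proof of Theorem \ref{th1}, we assume that $\SL_1(D)$ is stably $k$-rational.
Then so is every $R_{K/k}(\SL_1(D))$.

\begin{lemma}\label{lemW}
Let $\varphi:P_K\to M$ and $\varphi':P_{K'}\to M$ be maps of $G$-lattices with $W(\varphi)=W(\varphi')$.
Then $H(M,\varphi)\sim H(M,\varphi')$.
\end{lemma}
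\begin{proof}
Put $Y=H(M,\varphi)\times_{T_M}H(M,\varphi')$.
By symmetry, it suffices to show that $Y\sim H(M,\varphi)$.
Let $F$ be the function field of $H(M,\varphi)$ and $t\in T_M(F)$ be the image of the generic point.
The generic fiber of $Y\to H(M,\varphi)$ is given by the equation $\Nrd x'=c$, where $c=\varphi'^*(t)\in(K'\otimes_kF)^\times$.

Write $K'\otimes_kF=\prod_jF_j$ with fields $F\subset F_j\subset LF$, and $c=(c_j)$.
In $LF$ we have $c_j=\chi(t)$ for some $\chi\in\varphi'(P_{K'})\subset\varphi(P_K)+pM$.
Hence $c_j$ is a reduced norm from $D_{LF}$.
Since $[LF:F_j]$ is prime to $p$, Lemma \ref{lemNorm} shows that $c_j$ is a reduced norm from $D_{F_j}$.
So the generic fiber has an $F$-point.
It is therefore isomorphic to $R_{K'/k}(\SL_1(D))_F$, which is stably $F$-rational.
\end{proof}

Every submodule $W\subset M/pM$ equals $W(\varphi)$ for some map $\varphi$ from a free $\bZ[G]$-module.
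By Lemma \ref{lemW}, we may write $H(M,W)$ for $H(M,\varphi)$ when we work up to $\sim$.
We have
\begin{gather}
H(M\oplus M',W\oplus W')\sim H(M,W)\times H(M',W'),\label{eqSum}\\
H(M,0)\sim T_M,\qquad H(P_K,P_K/pP_K)\sim R_{K/k}(\GL_1(D))\sim{\rm Spec}\,k.\label{eqBasic}
\end{gather}

\begin{lemma}\label{lemMove}
Let $W\subset M/pM$ and $W'\subset M'/pM'$ be isomorphic $\bF_p[G]$-modules.
Then $H(M,W)\times T_{M'}\sim T_M\times H(M',W')$.
\end{lemma}
\begin{proof}
Let $\iota:W\to W'$ be an isomorphism.
By Maschke's theorem, $\iota$ and $-\iota^{-1}$ extend to $G$-maps $\overline{\alpha}:M/pM\to M'/pM'$ and $\overline{\beta}:M'/pM'\to M/pM$.
Choose integers $u,v$ with $u|G|+vp=1$.
If $\alpha_0:M\to M'$ is any $\bZ$-linear lift of $\overline{\alpha}$, then $\alpha=u\sum_{g\in G}g\alpha_0g^{-1}$ is a $G$-linear lift.
Lift $\overline{\beta}$ to $\beta$ in the same way, and consider the automorphisms
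\[
\theta_1(m,m')=(m,\,m'+\alpha(m)),\qquad\theta_2(m,m')=(m+\beta(m'),\,m')
\]
of the $G$-lattice $M\oplus M'$.
Modulo $p$, the composite $\theta_2\theta_1$ sends $(w,0)$ to $(0,\iota(w))$ for $w\in W$.
Thus $H(M\oplus M',W\oplus 0)\sim H(M\oplus M',0\oplus W')$, and we conclude by \eqref{eqSum} and \eqref{eqBasic}.
\end{proof}

{\it Proof of Theorem \ref{th1}} (ii).
By Lemma \ref{lemForm}, we have to prove that $H(M,W)\sim H(M',W')$ whenever $[M]^{fl}=[M']^{fl}$ and $[W]=[W']$.
Choose permutation lattices $P$, $P'$ with $W\oplus P/pP\simeq W'\oplus P'/pP'$.
Replace $(M,W)$ by $(M\oplus P,W\oplus P/pP)$, and likewise $(M',W')$.
By \eqref{eqSum} and \eqref{eqBasic}, this changes neither the stable birational classes nor the flabby classes.
So we may assume that $W\simeq W'$.

Take a free $\bZ[G]$-module $\Lambda$ of finite rank and a submodule $W_0\subset\Lambda/p\Lambda$ isomorphic to $W$.
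The torus $T_\Lambda$ is $k$-rational.
Hence Lemma \ref{lemMove} and Theorem \ref{thTori} give
\[
H(M,W)\sim T_M\times H(\Lambda,W_0)\sim T_{M'}\times H(\Lambda,W_0)\sim H(M',W').
\]
The criterion for stable rationality is the case $H'=1$.\qed\\

{\it Proof of Theorem \ref{th1}} (iii).
Put $M=M_H$ and $W=W_H$.
If $H$ is retract $k$-rational, then $[M]^{fl}$ is invertible by \eqref{eqSplit} and Theorem \ref{thTori}.
Conversely, let $[M]^{fl}$ be the class of an invertible lattice $I$.
Then $[M\oplus I]^{fl}=0$.
Choose a free module $\Lambda$ and $W'\subset\Lambda/p\Lambda$ such that $W\oplus W'$ is free over $\bF_p[G]$.
By the proof of (ii),
\[
H\times T_I\times H(\Lambda,W')\sim H(M\oplus I\oplus\Lambda,\,W\oplus 0\oplus W')\sim{\rm Spec}\,k.
\]
Thus $H$ is a direct factor of a $k$-rational variety, and so it is retract $k$-rational.\qed\\

The proof of (i) also identifies the Picard lattice, for every $p$.

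\begin{corollary}\label{corPic}
Let $H$ be of type $(D,L)$ and $X$ be a smooth compactification of $H$.
Then the similarity class of the $\Gal(\overline{k}/k)$-lattice $\Pic\overline{X}$ is $[M_H]^{fl}$.
\end{corollary}
\begin{proof}
Let $F$ be as in \eqref{eqSplit}.
Over $F$ the assertion follows from \eqref{eqSplit} and the case of tori.
Since $\overline{X}$ is rational, $\Pic X_{\overline{F}}=\Pic\overline{X}$.
The map $\Gal(\overline{F}/F)\to\Gal(\overline{k}/k)$ is onto, and the invariants of its kernel in a permutation lattice form a permutation lattice.
Taking these invariants gives the similarity over $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems \ref{th2} and \ref{th3}}\label{seProof2}

We begin by computing the two invariants for a semisimple group.

\begin{lemma}\label{lemSS}
Let $H=R_{K/k}(\SL_1(D))/\mu$ as in Theorem \ref{th2}.
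Then $M_H={\rm Ker}(P_K\to\widehat{\mu})$ and $W_H\simeq\widehat{\mu}$.
The lattice $M_H$ is invertible.
\end{lemma}
\begin{proof}
The homomorphism
\[
R_{K/k}(\SL_1(D))\times R_{K/k}(\bG_m)\to H^\sharp,\qquad(s,z)\mapsto(s\bmod\mu,\ sz),
\]
is surjective, and its kernel is $\mu$ embedded antidiagonally.
Hence $H^\sharp/[H^\sharp,H^\sharp]=R_{K/k}(\bG_m)/\mu$, whose character lattice is $M={\rm Ker}(P_K\to\widehat{\mu})$.
Since $\Nrd(sz)=z^p$, the map $P_K\to M$ is multiplication by $p$.
Therefore $W_H=pP_K/pM\simeq P_K/M=\widehat{\mu}$.

Multiplication by $p$ on $M$ factors through $P_K$, and multiplication by $|G|$ factors through the free module $\bZ[G]\otimes_\bZ M$.
As $p$ and $|G|$ are coprime, $M$ is a direct summand of $P_K\oplus(\bZ[G]\otimes_\bZ M)$.
\end{proof}

{\it Proof of Theorem \ref{th2}.}
The flabby class of an invertible lattice is invertible.
So (i) follows from Lemma \ref{lemSS} and Theorem \ref{th1} (iii).

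For (ii), by Theorem \ref{th1} and Lemma \ref{lemSS} it is enough to show that $[\widehat{\mu}]=[\widehat{\mu}']$ implies $[M_H]^{fl}=[M_{H'}]^{fl}$.
Let $P$ be a permutation lattice.
Replacing the surjection $P_K\to\widehat{\mu}$ by $P_K\oplus P\to\widehat{\mu}\oplus P/pP$ adds the permutation lattice $pP$ to its kernel.
So we may assume that $\widehat{\mu}=\widehat{\mu}'$.
The fiber product $N=P_K\times_{\widehat{\mu}}P_{K'}$ then fits into exact sequences
\[
0\to M_H\to N\to P_{K'}\to 0,\qquad 0\to M_{H'}\to N\to P_K\to 0.
\]
Hence $[M_H]^{fl}=[N]^{fl}=[M_{H'}]^{fl}$.\qed\\

When $G$ is cyclic, the criterion takes an explicit form.

\begin{corollary}\label{corCyc}
In Theorem \ref{th2}, let $G=\langle\sigma\rangle$ be cyclic of order $n$.
Then $H$ is stably $k$-rational if and only if the characteristic polynomial of $\sigma$ on $\widehat{\mu}$ is a product of cyclotomic polynomials $\Phi_d$ $(d\mid n)$ reduced modulo $p$.
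\end{corollary}
\begin{proof}
The transitive permutation modules are $\bF_p[x]/(x^d-1)$ for $d\mid n$.
They generate the same subgroup of the Grothendieck group as the modules $\bF_p[x]/(\Phi_d)$.
The assertion follows because the $\Phi_d$ are pairwise coprime modulo $p$ and a semisimple module is determined by its characteristic polynomial.
\end{proof}

{\it Proof of Theorem \ref{th3}.}
(i) The first assertion is Theorem \ref{th2} (i).
By Lemma \ref{lemSS}, $M_H$ is the ideal $(2,\,1+\sigma+\sigma^3)$ of $\bZ[G]$.
In $\bZ[G]$ we have
\[
(1+\sigma-\sigma^3)(1+\sigma^3-\sigma^4+\sigma^5)=2.
\]
So $M_H$ is generated by the non-zero-divisor $1+\sigma-\sigma^3$, and $M_H\simeq\bZ[G]$.
Equivalently, $R_{L/k}(\bG_m)/\mu\simeq R_{L/k}(\bG_m)$.
Over a field which splits $D$, the group $H$ becomes isomorphic to $R_{L/k}(\SL_2)/\mu$.
The open Bruhat cell of the latter is
\[
R_{L/k}(\bG_a)\times\bigl(R_{L/k}(\bG_m)/\mu\bigr)\times R_{L/k}(\bG_a),
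\]
which is rational.

Over $L$ we have $H_L=S^7/\mu_L$, where $S=\SL_1(D)_L$ and $\mu_L\subset\{\pm1\}^7$ has order $8$.
After renumbering the factors,
\[
\mu_L=\{(\varepsilon,m_1(\varepsilon),\ldots,m_4(\varepsilon))\mid\varepsilon\in\{\pm1\}^3\}
\]
for some monomials $m_j$ in three variables.
Fix an order of the factors in each $m_j$.
The automorphism $(x,(y_j))\mapsto(x,(y_jm_j(x)^{-1}))$ of the variety $S^3\times S^4$ carries the translation action of $\mu_L$ to that of $\{\pm1\}^3\times\{1\}$.
Hence $H_L\simeq\PGL_1(D)_L^3\times S^4$ as a variety.
This is $L$-rational, since $\PGL_1(D)$ is open in $\mathbb{P}^3$ and $S$ is a smooth affine quadric with a rational point.

(ii) This follows from Corollary \ref{corPic}, since $[M_H]^{fl}=[\bZ[G]]^{fl}=0$.

(iii) The simple $\bF_2[G]$-modules are $\bF_2$ and
\[
W_1=\bF_2[G]/(1+\sigma+\sigma^3),\qquad W_2=\bF_2[G]/(1+\sigma^2+\sigma^3).
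\]
Let $\delta(W)$ be the multiplicity of $W_1$ in $W$ minus that of $W_2$.
The transitive permutation modules are $\bF_2$ and $\bF_2[G]\simeq\bF_2\oplus W_1\oplus W_2$, so $\delta(W)$ depends only on $[W]$.
The group $H^n$ corresponds to $K=L^n$ and the module $W_1^{\oplus n}$, for which $\delta=n$.
By Theorem \ref{th2} (ii), the groups $H^n$ $(n\geq 0)$ are pairwise inequivalent.
In particular, $H^n$ is not stably $k$-rational for $n\geq 1$.

Suppose that $H^n\sim T$ for some $k$-torus $T$.
By (i), $T$ is stably rational over the function field $F$ of the conic of $D$.
The extension $F/k$ is regular, so it does not change the splitting group of $T$.
By Theorem \ref{thTori}, $T$ is stably $k$-rational.
Hence $n=0$.\qed

\begin{corollary}\label{corLoc}
There is a semisimple $\bQ$-group which is rational over $\mathbb{R}$ and over every $\bQ_\ell$, is retract $\bQ$-rational and has a stably permutation Picard lattice, but is not stably $\bQ$-rational.
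\end{corollary}
\begin{proof}
In Theorem \ref{th3}, let $L$ be the subfield of degree $7$ of $\bQ(\zeta_{29})$, and let $D$ be the quaternion algebra ramified exactly at $17$ and $\infty$.
The field $L$ is real.
Since $17^2\equiv-1\pmod{29}$, the prime $17$ splits completely in $L$.
So every completion of $\bQ$ either splits $D$ or contains $L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: isotropic groups over $\ell$-adic fields}\label{seApp}

Let $H$ be any connected reductive $k$-group and $Z$ be the centralizer of a maximal $k$-split torus of $H$.
The open Bruhat cell shows that $H$ is $k$-birational to the product of $Z$ and an affine space (see Borel and Tits \cite{BT65}).
So Theorem \ref{th1} applies whenever $Z$ is of type $(D,L)$.
Over $\ell$-adic fields this covers groups of many Dynkin types.

\begin{corollary}\label{corAdic}
Let $k$ be a finite extension of $\bQ_\ell$, $D$ be the quaternion division $k$-algebra and $L/k$ be a Galois extension of odd degree.
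Let $H$ be a connected reductive $k$-group such that $H_L$ is an inner form of a split group.
Assume that the semisimple anisotropic kernel $[Z,Z]$ has only factors of type $A_1$.
Then $Z$ is of type $(D,L)$, and $H$ is stably $k$-rational if and only if $[M_Z]^{fl}=0$ and $[W_Z]=0$.
\end{corollary}
\begin{proof}
The Galois action on the based root datum of $H$ factors through $G$, and it induces the action on the based root datum of $Z$.
Hence $Z/[Z,Z]$ is split by $L$, and $Z^{\rm ad}=\prod_iR_{K_i/k}(\PGL_1(D_i))$ for subfields $K_i\subset L$ and quaternion division $K_i$-algebras $D_i$.
As $[K_i:k]$ is odd, $D_{K_i}$ is a division algebra.
The field $K_i$ has only one quaternion division algebra, so $D_i\simeq D_{K_i}$.
Now apply Theorem \ref{th1} to $Z\sim H$.
\end{proof}

By the tables of Tits \cite{Tit66}, the assumption on $[Z,Z]$ holds automatically if $H_{\overline{k}}$ has no simple factor of type $A_n$ $(n\geq 2)$, $D_{2n+1}$ or $E_6$.

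\end{document}
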